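# Maximum Edge-Disjoint Paths in Minor-Free Graphs: Polylogarithmic Dependence on the Excluded Minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the integrality gap of the multicommodity flow relaxation of the maximum edge-disjoint paths problem (MEDP) when congestion 2 is allowed. This gap is constant in planar graphs and polylogarithmic in general graphs. Chekuri, Naves and Shepherd conjectured that it is constant in every proper minor-closed class, and proved a bound of $O(g\log^2 (g+1))$, with congestion 3, for genus $g$.

We prove that the gap is $(\log h\Delta)^{O(1)}$ in $K_h$-minor-free graphs of maximum degree $\Delta$. This gives $(\log (g+2))^{O(1)}$ for genus $g$, with arbitrary degrees and capacities. The dependence on $h$ and on $g$ is optimal up to the exponent, and the bound contains the planar and the general gap theorems as its two extreme cases. The same argument gives $h^{O(1)}$ in all $K_h$-minor-free graphs, which proves the conjecture. It does not use the graph minor structure theorem.

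## 1 Introduction

An instance of MEDP consists of an undirected graph $G$ with positive integer capacities $c_e$, and a list of node pairs called *demands*. The goal is to join as many demands as possible by paths that respect the capacities. A routing has *congestion* $c$ if each edge $e$ lies on at most $c\cdot c_e$ paths. Writing $\mathcal P_i$ for the set of paths joining the $i$-th demand, the flow relaxation is

$$\max \sum_P f_P \quad\text{subject to}\quad \sum_{P\in\mathcal P_i} f_P\le 1\ \ \forall i,\qquad \sum_{P\ni e} f_P\le c_e\ \ \forall e,\qquad f\ge 0 .$$

Without congestion, its integrality gap is $\Omega(\sqrt n)$ already in planar graphs [15]. With congestion 2 it is $O(1)$ in planar graphs [7, 23] and $(\log n)^{O(1)}$ in general graphs [9, 11]. For each fixed congestion $c$, some instances have gap $(\log n)^{\Omega(1/c)}$ [2].

Chekuri, Naves and Shepherd [8] proposed that excluded minors explain the difference.

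**Conjecture 1 ([8]).** *In every proper minor-closed class, the integrality gap with congestion 2 is bounded by a constant.*

They proved a bound of $2^{O(k)}$ for treewidth $k$, later improved to $O(k^3)$ [14]. They also proved a bound of $O(g\log^2(g+1))$ with congestion 3 for genus $g>0$, and handled $k$-sums at the price of additional congestion. Vortices were the remaining obstacle.

Every $n$-node graph excludes $K_{n+1}$. So the most one can hope for in $K_h$-minor-free graphs is a power of $\log h$, and such a bound would cover the planar and general theorems at once. For the fractional analogue, the ratio of minimum multicut to maximum multiflow, the optimal bound $O(\log h)$ was recently established by Conroy and Filtser [13]. Our main result is an integral counterpart. Let $\Delta$ be the largest total capacity of the edges at a node.

**Theorem 1.1.** *In $K_h$-minor-free graphs, the integrality gap with congestion 2 is $(\log h\Delta)^{O(1)}$.*

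On a surface, the degree can be reduced without changing the genus. This gives an exponential improvement on the genus bound of [8], with smaller congestion.

**Theorem 1.2.** *In graphs of genus $g$, with arbitrary degrees and capacities, the integrality gap with congestion 2 is $(\log(g+2))^{O(1)}$.*

Both bounds are optimal up to the exponent, even for $\Delta=4$ and any fixed congestion (Section 6). The degree enters the proof of Theorem 1.1 only through one lemma. Using a trivial substitute for that lemma proves Conjecture 1.

**Theorem 1.3.** *In $K_h$-minor-free graphs, with arbitrary degrees and capacities, the integrality gap with congestion 2 is $h^{O(1)}$.*

All three theorems are existence statements. We do not give polynomial-time algorithms, and we do not know whether $\Delta$ can be removed from Theorem 1.1.

**A brief discussion of technical ideas and related work.** We route in the intersection graph of a family of connected subgraphs that covers each edge at most twice. A dense part of this intersection graph behaves like a node of high degree, and we call it a hub. Minor-freeness is used to force hubs to exist. This keeps the loss polylogarithmic: a polynomial in $h$ may appear in the *density* of the intersections, because we pay only its logarithm.

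Section 4 treats well-linked instances. It follows the scheme of [9, 11, 5], in which a cut-matching game [18] is played in disjoint clusters. We play the game on $h^{O(1)}$ groups of paths instead of on individual terminals. The idea that two path systems must either intersect densely or yield a clique minor goes back to Reed and Wood [21] and Kawarabayashi and Kobayashi [16].

Section 5 avoids the logarithmic loss of the well-linked decomposition of [6]. As in [7, 8], we cut off minimal sets whose boundary is small compared with their flow. Either these sets can be cheaply grouped into clusters containing few of them, and a shallow decomposition suffices, or much flow can be sent between them. In the second case we show that the flow yields hubs outside the sets, and each set routes its demands through its own hubs.

## 2 Preliminaries

We replace an edge of capacity $c$ by $c$ parallel edges. Throughout, $h\ge3$, $\operatorname{polylog} z$ means $(\log z)^{O(1)}$, and all implicit constants are absolute. To *route* demands means to route them with congestion 2. One demand can always be routed when the LP value is positive, so we may assume that this value exceeds the loss we claim.

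We write $\delta(S)$ for the number of edges leaving $S$, and $e(A,B)$ for the number of edges between disjoint sets $A$ and $B$. Two subgraphs *meet* if they share a node.

It is convenient to let a fractional solution $f$ use walks, where a walk counts once on each edge it contains. The *marginal* $x(v)$ is the weight of the walks ending at $v$. Thus $x(V)$ is twice the value of $f$. Node weights $\pi$ are *$\alpha$-well-linked* if $\delta(S)\ge\alpha\min\{\pi(S),\pi(V\setminus S)\}$ for all $S$. A node set is $\alpha$-well-linked if its indicator function is.

### 2.1 Minor-free graphs

**Theorem 2.1.** *Let $G$ be $K_h$-minor-free, with $n$ nodes.*

1. *[19, 24] If $G$ is simple, it has at most $dn$ edges, where $d=O(h\sqrt{\log h})$.*
2. *[1] Its nodes can be partitioned into $A,B,Z$ with $|A|,|B|\le 2n/3$, $|Z|\le h^{3/2}\sqrt n$ and $e(A,B)=0$.*
3. *[13] For any set of node pairs, the minimum number of edges separating all pairs is $O(\log h)$ times the maximum total fractional flow between the pairs.*

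### 2.2 Path-of-sets systems

A set is *node-well-linked* if any two disjoint subsets of equal size are joined by a full set of node-disjoint paths. A *strong path-of-sets system* of length $\ell$ and width $w$ consists of disjoint connected subgraphs $S_1,\dots,S_\ell$ and disjoint $w$-sets $A_i,B_i\subseteq V(S_i)$ with the following properties.

- Each of $A_i,B_i$ is node-well-linked in $S_i$, and $w$ disjoint paths join them in $S_i$.
- For $i<\ell$, there are $w$ paths from $B_i$ to $A_{i+1}$. All these connecting paths are disjoint, and their interiors avoid the subgraphs $S_j$.

**Theorem 2.2 (Chuzhoy [10], Sections 3–4 of the full version).** *There is a constant $c$ such that the following holds. If $T$ is node-well-linked in a graph of maximum degree 3 and $|T|\ge c\ell^c$, then there is a strong path-of-sets system of length $\ell$ and width at least $|T|/(c\ell^c)$, with $A_1\subseteq T$.*

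The inclusion $A_1\subseteq T$ is part of Chuzhoy's construction. It starts from one cluster whose end sets lie in $T$, and each splitting step retains a subset of each end set. It is important for us that there is no loss in terms of $\log|T|$. We use the following edge version.

**Lemma 2.3.** *Let $T$ be a 1-well-linked set of leaves of any graph $G$, and let $\ell\ge1$. There are $w=\lfloor |T|/(2\ell)^{O(1)}\rfloor$ edge-disjoint trails, called* rails*, that start at distinct leaves of $T$, and edge-disjoint subgraphs $C_1,\dots,C_\ell$ of $G-T$, called* clusters*, such that:*

- *each rail has a designated node, its* port*, in each cluster, and ends at its port in $C_\ell$;*
- *in each cluster, the ports of any two disjoint equal-size sets of rails can be matched by edge-disjoint trails.*

*Proof.* Replace each node of degree $r>3$ by an $r\times r$ grid, with its edges attached along the first row. Then expand every node of degree 4 into a 4-cycle. A cut of either gadget has at least as many edges as there are attachments on its minority side. So $T$ remains 1-well-linked.

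In maximum degree 3, such a set contains a node-well-linked subset of size $\Omega(|T|)$ [5, Section 2.4]. Apply Theorem 2.2 with length $\ell+1$, use $A_2,\dots,A_{\ell+1}$ as ports, and contract the gadgets. ∎

## 3 Technical Ingredients

### 3.1 Well-linked decompositions

The first lemma is the decomposition of [6], stopped early.

**Lemma 3.1.** *Let $\pi$ be node weights, $0<\alpha\le1$ and $r\ge2$. One can delete at most $\alpha\pi(V)\lceil\log_2 r\rceil$ edges so that, in every component $C$, either $\pi$ is $\alpha$-well-linked or $\pi(C)\le\pi(V)/r$.*

*Proof.* While a component violates both conditions, delete the edges of a violated cut. Charge $\alpha$ per unit of weight to the lighter side. Each charge to a node halves the weight of its component, so a node is charged at most $\lceil\log_2 r\rceil$ times. ∎

### 3.2 Routing along chains

In a family of connected subgraphs, a *chain* is a sequence of members in which consecutive members meet. When chains carry weights, the *load* of a member is the total weight of the chains containing it.

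**Lemma 3.2.** *Suppose that $N$ connected subgraphs cover each edge at most twice. Suppose that chains of total weight $F$ are given, each assigned to a demand whose two ends it contains. If each demand has weight at most 1 and all loads are at most $\lambda\ge1$, then $F^2/(8\lambda^2N)$ demands can be routed.*

*Proof.* Chains with at most $D=2\lambda N/F$ distinct members have total weight at least $F/2$, and $D\ge2$. Greedily choose such chains with no common member and no common demand. Each choice eliminates weight at most $\lambda D+1\le 2\lambda D$. Each chosen chain contains a path for its demand, and these paths have congestion 2. ∎

### 3.3 A cut-matching game

Let $t$ be even. In each round we choose a bisection of $t$ nodes, and an opponent adds an $m$-regular bipartite multigraph across it. A partition is *balanced* if both sides have at least $t/4$ nodes. The following is the entropy strategy of Khandekar, Khot, Orecchia and Vishnoi [17].

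**Lemma 3.3.** *Within $5\ln t$ rounds we can ensure that at least $mt/100$ edges cross every balanced partition.*

*Proof.* Each node $v$ holds a probability distribution $p_v$, initially concentrated on $v$. After a round, replace $p_v$ by the average of $(p_u+p_v)/2$ over the $m$ new edges $uv$. The total entropy $\sum_v H(p_v)$ starts at 0 and never exceeds $t\ln t$.

Suppose that fewer than $mt/100$ edges cross a balanced partition $(A,B)$ with $|A|\le|B|$. Each edge has carried mass $1/(2m)$ in each direction, so
$$\sum_{a\in A}p_a(B)+\sum_{b\in B}p_b(A)\le t/100 .$$
Choose a bisection with $A$ inside one side. At least $mt/4$ new edges $ab$ have $a\in A$ and $b\in B$. Over these edges, the total variation distance between $p_a$ and $p_b$ averages at least $24/25$.

By concavity of entropy and Pinsker's inequality, the total entropy grows by at least $\frac1m\sum_{ab}d_{TV}(p_a,p_b)^2\ge\frac t4(24/25)^2>t/5$. ∎

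Fix an even number $t_h=\Theta(h^4)$, with a sufficiently large implicit constant.

**Lemma 3.4.** *Let $\Gamma$ be a multigraph on $t=t_h$ nodes with maximum degree at most $5m\ln t$. If at least $mt/200$ edges cross every balanced partition, then $\Gamma$ has a $K_h$ minor.*

*Proof.* Otherwise take $A,B,Z$ from Theorem 2.1(2). Since $|Z|\le t/12$, the set $A$ and its complement form a balanced partition. At most $5m\ln t\cdot h^{3/2}\sqrt t<mt/200$ edges cross it. ∎

### 3.4 Hubs

The next lemma converts dense intersections into hubs. Its proof uses the entropy increments of a stationary random walk, as in [3].

**Lemma 3.5.** *Let $\mathcal P$ and $\mathcal Q$ be families of connected subgraphs, possibly with common members. Let $\mathcal P$ be partitioned into classes $\mathcal P_u$ with $|\mathcal P_u|\le n_u$, where $n_u\ge1$, and put $N=\sum_u n_u$. For $K\ge2$ and $0<\gamma\le1/2$, one of the following holds.*

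- *(a) After at most $2\gamma N$ members are discarded, every remaining member of $\mathcal Q$ meets fewer than $n_u/K$ remaining members of $\mathcal P_u$, for every $u$.*
- *(b) There are disjoint subsets of $\mathcal P$, called* hubs*, of total size at least $\gamma N/8$. Each lies in one class, and each class contains at most $8K$ hubs. Moreover, suppose that weights are given on pairs of members lying in a common hub, with total weight at most $\mu$ at each member. Then the weight of each pair can be distributed over chains in $\mathcal P\cup\mathcal Q$ joining the pair, so that all loads are $O(\mu\gamma^{-1}\log(K/\gamma))$.*

*Proof.* Let $b_u=\lceil n_u/K\rceil$. We build a bipartite graph between a copy of $\mathcal Q$ and a copy of $\mathcal P$. While some unused $Q\in\mathcal Q$ meets $b_u$ members of some $\mathcal P_u$ whose current degrees are less than $b_u$, join $Q$ to exactly $b_u$ such members and declare it used.

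Let $q_u$ members of $\mathcal Q$ be used for class $u$. Counting edges shows that $q_u\le n_u$, and that at most $q_u$ members of $\mathcal P_u$ reach degree $b_u$. If $\sum_u q_u\le\gamma N$, discard these saturated members and the used members of $\mathcal Q$. This gives (a).

Otherwise the classes with $q_u\ge\gamma n_u/2$ have $\sum q_u\ge\gamma N/2$. Fix such a class and omit the subscript. Its graph has $qb$ edges and at most $2n$ vertices. Repeatedly delete vertices of degree less than $\gamma b/8$. At least $qb/2$ edges remain.

Let $X_0,X_1,\dots$ be the stationary random walk on the remaining graph. Let $p^j_a$ be the distribution after $j$ steps from $a$, and put $H_j=H(X_j\mid X_0)$. Then $H_1\ge\ln(\gamma b/8)$ and $H_j\le\ln(2n)$ for all $j$. Hence some $j=O(\log(K/\gamma))$, with $j\ge1$, has $H_{j+1}-H_j\le1/64$. By stationarity and the Markov property,
$$H_{j+1}-H_j=I(X_1;X_{j+1}\mid X_0)=\mathbb E\,\mathrm{KL}\big(p^j_{X_1}\,\big\|\,p^{j+1}_{X_0}\big).$$
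The event that $X_0$ is on the $\mathcal Q$ side has probability $1/2$. So at least three quarters of the edges $Qa$ satisfy $\mathrm{KL}(p^j_a\|p^{j+1}_Q)\le1/8$. Call these edges *good*. For them, $d_{TV}(p^j_a,p^{j+1}_Q)\le1/4$.

While some $Q$ has at least $b/8$ good edges to members not yet in hubs, make those members a new hub. This creates at most $8n/b\le8K$ hubs. Of the at least $3qb/8$ good edges, fewer than $qb/8$ finally end outside the hubs. So the hubs of this class contain at least $q/4$ members.

If $a,a'$ lie in one hub, then $\min\{p^j_a,p^j_{a'}\}$ has mass at least $1/2$. Choose an endpoint from its normalization, and join $a$ and $a'$ to that endpoint by conditioned random walks. The law of each walk is at most twice its unconditioned law. For any vertex $y$ and any step $i$,
$$\sum_a p^i_a(y)\le\frac{8}{\gamma b}\sum_a\deg(a)\,p^i_a(y)=\frac{8\deg(y)}{\gamma b}\le\frac8\gamma .$$
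Summing over $i\le j$ bounds the loads. Each subgraph is represented by at most two vertices over all classes. ∎

### 3.5 Rerouting

The last ingredient is due to Conforti, Hassin and Ravi [12].

**Lemma 3.6.** *Let $\mathcal R$ be a family of edge-disjoint trails. Let $\mathcal A$ be a family of edge-disjoint paths that end at the last nodes of distinct members of $\mathcal R$. Then there are an injection $\sigma:\mathcal A\to\mathcal R$ and connected subgraphs $A'$, for $A\in\mathcal A$, such that $A'$ contains the first node of $A$ and the last node of $\sigma(A)$. The subgraphs $A'$ and the trails outside $\sigma(\mathcal A)$ are pairwise edge-disjoint.*

*Proof.* Append a private edge to each trail, and also to the path ending there, if any. Form a bipartite multigraph between $\mathcal A$ and $\mathcal R$ with one edge for each shared edge. Paths prefer earlier edges and trails prefer later ones.

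Take a stable matching. It covers $\mathcal A$, since the appended edge of a path is the first choice of a trail. Let $A'$ consist of $A$ before its matched edge and $\sigma(A)$ from that edge on. If an edge of this prefix of $A$ lies on a trail $R$, then stability says that $R$ is matched at a later edge. This gives the required disjointness. Finally remove the appended edges. ∎

## 4 MEDP in Well-Linked Instances

This section proves the following theorem. There is no assumption on degrees.

**Theorem 4.1.** *Let $G$ be $K_h$-minor-free, and let a fractional solution of value $F$ have $\alpha$-well-linked marginals, where $\alpha\le1$. Then $\Omega(\alpha F/\operatorname{polylog}h)$ demands can be routed.*

**Selecting terminals.** We may assume that $G$ is connected. Move the ends of each demand to two new leaves, called terminals. This preserves $\alpha$-well-linkedness.

By the usual spanning tree grouping (see [6], or the proof of [8, Lemma 3.1]), the terminals can be partitioned into groups of weight between $10/\alpha$ and $30/\alpha$ that are spanned by edge-disjoint trees. Choose a maximal set of demands no two of which have terminals in a common group. It has at least $\alpha F/60$ members. If half of them have both terminals in one group, route them in the trees.

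Otherwise keep those with terminals in different groups. Let $X$ be their terminal set, and put $n=|X|=\Omega(\alpha F)$. A cut $\delta(S)$ splits at most $\delta(S)$ trees, and its lighter side wholly contains at most $\delta(S)/10$ groups. Therefore
$$\min\{|X\cap S|,|X\setminus S|\}\le1.1\,\delta(S)\qquad\text{for all }S.\tag{1}$$
Call $S$ *small* if $|X\cap S|\le n/4$. By (1),
$$\delta(S)\le n/5\ \text{ and }\ |X\cap S|\le3n/4\quad\Longrightarrow\quad S\text{ is small}.\tag{2}$$

**A path and its rails.** Let $\lambda(Y)$ be the minimum of $\delta(S)$ over small sets $S\supseteq Y$.

Suppose first that $\lambda(\{v\})>n/10$ for some node $v$. Let $X'$ be the terminals of $\lfloor n/20\rfloor$ demands. If $v\in W$ and $\delta(W)\le n/10$, then $W$ is not small, so (1) and (2) give $|X\setminus W|\le1.1\delta(W)$. Thus every $W\ni v$ satisfies $\delta(W)+|X'\cap W|\ge|X'|/1.1$. By max-flow min-cut, all but $|X'|/11$ nodes of $X'$ have edge-disjoint paths to $v$. This routes $\Omega(n)$ demands. So assume $\lambda(\{v\})\le n/10$ for all $v$.

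There is a path $P_0$ such that each component of $G-P_0$ has at most $n/2$ terminals. To find it, keep extending a path into the component that has more than $n/2$ terminals, as long as one exists.

We have $\lambda(P_0)>n/5$. Indeed, let $S\supseteq V(P_0)$ be small with $\delta(S)\le n/5$. By (1), each component $C$ of $G-S$ has at most $1.1\delta(C)$ terminals. These sum to less than $3n/4$, which is impossible.

Let $P$ be the shortest initial part of $P_0$ with $\lambda(P)>n/10$. Taking the union of minimizers for its last node and for the rest, and using (2), shows that $\lambda(P)\le n/5$. Fix a small $S\supseteq V(P)$ with $\delta(S)=\lambda(P)$. It has two properties.

- Every set between $V(P)$ and $S$ is small. By Menger's theorem, the edges leaving $S$ are therefore the last edges of $\delta(S)$ edge-disjoint paths from $P$ that otherwise stay in $S$. We may assume that each meets $P$ only in its first node.
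- Let $(W,W')$ partition $V\setminus S$, with $|X\cap W|\le n/2$. Then $e(W,W')\ge e(S,W)$. Otherwise $\delta(S\cup W)<\delta(S)$, and $S\cup W$ is small by (2).

Represent each edge leaving $S$ by a leaf attached to $G-S$. By the second property, these leaves are 1-well-linked. Set
$$t=t_h,\qquad K=t^5,\qquad \ell_1=\lceil5\ln t\rceil,\qquad \ell=\ell_1+\lceil5\ln(32K)\rceil+1 .$$
Apply Lemma 2.3, and use the first property to extend the rails back to $P$. We obtain $w=n/\operatorname{polylog}h$ rails, each meeting $P$ only in its first node, and $\ell$ clusters that avoid $P$.

**Connecting the terminals.** Let $X'$ be the terminals of $\lfloor w/8\rfloor$ demands. We claim that at least $|X'|/1.1$ of them have edge-disjoint paths to the last nodes of distinct rails. If not, there is a set $W$ with
$$\delta(W)+|X'\cap W|+\#\{\text{rails ending outside }W\}<|X'|/1.1\le w/4 .$$
More than $3w/4$ rails lie inside $W$. Each contains an edge leaving $S$, so $\delta(S\cup W)<\delta(S)$. By (2) and the choice of $S$, this forces $|X\cap W|>n/2$. Now (1) gives $|X'\setminus W|\le1.1\delta(W)$, contradicting the displayed inequality.

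Apply Lemma 3.6 to these paths and the rails. At least $3w/4$ rails *survive*. At least $w/11$ demands have, at each terminal, an *access subgraph* leading to the last node of its own non-surviving rail.

The surviving rails and the access subgraphs are edge-disjoint; color them red. We will use each cluster for one system of edge-disjoint trails; color these blue. The red and blue subgraphs cover each edge at most twice, and there are $O(w\ell)$ of them.

**Lemma 4.2.** *Using only $C_1,\dots,C_{\ell_1}$, one can find at most $8K$ disjoint sets of surviving rails, of total size $\Omega(w/\log^2h)$, with the following property. Weighted pairs of rails lying in a common set, with total weight at most $\mu$ at each rail, can be joined by chains of red and blue subgraphs with loads $O(\mu\log^3h)$.*

*Proof.* If $w\le K$, use singletons. Otherwise let $m=\lfloor3w/(4t)\rfloor$. Order the surviving rails by their first nodes along $P$, and form $t$ groups of $m$ consecutive rails.

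Play the game of Lemma 3.3 on these groups, answering each bisection by blue trails in a new cluster. An edge of the resulting multigraph is represented by a *link*, consisting of a blue trail and the two rails it joins.

Apply Lemma 3.5 with $\mathcal P=\mathcal Q$ the family of these rails and blue trails. Use a single class, $N=mt\ell_1$, and $\gamma=1/(2000\ell_1^2)$. Suppose that (a) holds. We remove links in three steps.

1. Remove the links containing a discarded member. There are at most $2\gamma N\ell_1=mt/1000$.
2. At most $t-1$ nodes of $P$ start rails of two different groups, and fewer than $N/K$ remaining rails start at any node. Remove the links containing these rails. There are at most $\ell_1tN/K\le mt/1000$. The remaining rails of different groups now start on disjoint subpaths of $P$.
3. For each pair of groups joined by fewer than $m/(1000t)$ remaining links, remove those links. There are at most $mt/2000$ in all.

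At least $mt/200$ links still cross every balanced partition. By Lemma 3.4, the remaining multigraph has a $K_h$ minor.

Each remaining link meets fewer than $3\ell_1N/K$ remaining links, and $t^2\cdot3\ell_1N/K<m/(1000t)$. So we can greedily choose pairwise node-disjoint links, one for each adjacent pair of groups. Together with the subpaths of $P$, they exhibit the underlying simple graph as a minor of $G$. This is a contradiction.

Hence (b) holds, with hubs of total size $\Omega(w/\log h)$. Replace each blue member of a hub by one of the two rails it joins. A rail arises from at most $\ell_1+1$ members; keep one occurrence. The resulting sets have the required properties. ∎

**Routing between the hubs.** Let $w'$ be the total size of these sets. By discarding rails, we may assume that $32\le w'\le w/10$, and still $w'=\Omega(w/\log^2h)$.

Divide the sets into groups of exactly $m'=\lceil w'/(32K)\rceil$ rails. At most $w'/4$ rails are left over. Dropping one group if necessary, we obtain an even number $t'\le32K$ of groups, with $m't'\ge w'/2$.

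Choose $m't'/2$ demands that have access subgraphs. In $C_\ell$, join their access subgraphs bijectively to the $m't'$ rails by blue trails. This attaches $m'$ terminals to each group. Then play the game of Lemma 3.3 on the $t'$ groups, using the remaining clusters. Let $\Gamma$ be the resulting multigraph, with each terminal added as a leaf at its group.

Delete fewer than $m't'/100$ edges from $\Gamma$. No balanced partition of the groups is separated, so one component contains more than three quarters of the groups. Fewer than $m't'/2$ terminals lie outside it, so it contains both ends of some demand.

Since $\Gamma$ has no $K_{t'+1}$ minor, Theorem 2.1(3) gives a flow of value $\Omega(m't'/\log K)=w/\operatorname{polylog}h$ between the demands in $\Gamma$. The leaf edges limit each demand to one unit.

Turn the flow paths into chains. An edge between groups becomes its link. A leaf edge becomes an access subgraph, a blue trail and a rail. A passage through a group becomes a chain from Lemma 4.2, which applies with $\mu=O(\ell)$. All loads are $\operatorname{polylog}h$. Lemma 3.2 now routes $w/\operatorname{polylog}h$ demands, which proves Theorem 4.1. ∎

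We will use the theorem through the following consequence as well.

**Corollary 4.3.** *Let $G$ be $K_h$-minor-free. If every walk of a fractional solution of value $F$ meets a fixed set of $p$ nodes, then $\Omega(F/\operatorname{polylog}(hp))$ demands can be routed.*

*Proof.* Assign each walk to one of the $p$ nodes on it, and let $\pi$ be the assigned weight. Apply Lemma 3.1 with $r=2p$ and $\alpha=1/(4\lceil\log_2 2p\rceil)$. At most $F/4$ edges are deleted, and components that are not well-linked have total weight at most $F/2$. So flow of value at least $F/4$ survives inside components where $\pi$ is $\alpha$-well-linked.

Let $A$ be the $\pi$-lighter side of a cut in such a component. A surviving walk with an end in $A$ either crosses the cut or is assigned to a node of $A$. The surviving marginals therefore satisfy $x(A)\le2\pi(A)+2\delta(A)\le4\delta(A)/\alpha$. Apply Theorem 4.1 in each component. ∎

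## 5 MEDP in Minor-Free Graphs

We prove Theorems 1.1 and 1.3 together. Let $G$ be $K_h$-minor-free, and let $f$ be a fractional solution supported on paths, with value $F$ and marginals $x$. Choose one of two settings:

- **(I)** $L=\lceil5\ln t_h\rceil$, $B=2t_h\Delta$, $M=136LB$;
- **(II)** $L=M=h$, $B=0$.

**Theorem 5.1.** *In either setting, $F/(L\log h+\log M)^{O(1)}$ demands can be routed.*

Setting (I) gives Theorem 1.1, and setting (II) gives Theorem 1.3.

### 5.1 Units

Put $\rho=1/30$ and $\psi(z)=\rho z+\min\{\rho z,B\}$. This function is nondecreasing, subadditive and $2\rho$-Lipschitz.

We partition the nodes into *units* $U_1,U_2,\dots$. At step $i$, let $G_i$ be the graph left after deleting the earlier units. For $A\subseteq V(G_i)$ define
$$\omega_i(A)=x(A)+e(A,U_1\cup\dots\cup U_{i-1}).$$
A nonempty set $A$ is *closed* at step $i$ if $\delta_{G_i}(A)\le\psi(\omega_i(A))$. The set $V(G_i)$ is closed. Let $U_i$ be a closed set minimizing $x(U_i)$ and, subject to this, $|U_i|$.

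No proper subset of $U_i$ is closed at step $i$. By subadditivity, $U_i$ is connected.

An edge between different units is a *crossing edge*. Their number $\chi$ satisfies $\chi\le2\rho(2F+\chi)$, so $\chi\le F/7$.

**Lemma 5.2.** *In setting (I), let $(A,A')$ partition a unit, with $e(A,A')\le B/2$. Then one side is incident with at most $33B$ crossing edges.*

*Proof.* Let the unit be $U$, work at the step when it was chosen, and assume both sides are nonempty. If $\omega(A),\omega(A')\ge B/\rho$, then
$$\delta_{G_i}(A)+\delta_{G_i}(A')\le\psi(\omega(U))+B=\psi(\omega(A))+\psi(\omega(A')).$$
One side would then be closed. So we may assume $\omega(A)<30B$, and $A$ has fewer than $30B$ edges to earlier units.

If $A$ had at least $3B$ edges to later units, then
$$\delta_{G_i}(A')\le\psi(\omega(U))-3B+B/2\le\psi(\omega(U))-2\rho\,\omega(A)\le\psi(\omega(A')).$$
This would make $A'$ closed. ∎

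The next lemma is the only place where $\Delta$ matters. Its proof uses the matroid of a tangle [22] and builds an expander minor from matchings in disjoint clusters, as in [4].

**Lemma 5.3.** *There do not exist $L$ units and $M$ disjoint connected node sets, disjoint from these units, such that each set is adjacent to each of the units.*

*Proof.* In setting (II) they would give a $K_{h,h}$ minor, and hence a $K_h$ minor.

In setting (I), write $t=t_h$ and $b=34B$, so that $M=4Lb$. For each set and each unit, fix an edge between them, and call its end in the unit a *foot*.

Consider one of the units $U$. A *separation* is a pair $(A,A')$ with union $U$ and no edge between $A\setminus A'$ and $A'\setminus A$. Its *order* is $|A\cap A'|$. Call a subset of $U$ *light* if it is incident with at most $b$ crossing edges.

If a separation has order at most $t$, then $e(A,U\setminus A)\le t\Delta=B/2$. By Lemma 5.2, one of its sides is light. Since $U$ is incident with at least $4b$ crossing edges, it follows that *a side of such a separation is light as soon as it is incident with at most $2b$ crossing edges*.

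Call $Z\subseteq U$ *free* if no separation $(A,A')$ of order less than $|Z|$ has $Z\subseteq A$ with $A$ light. Let $Z$ be free with $|Z|<t$. Choose a separation $(A,A')$ of order at most $|Z|$ with $Z\subseteq A$, $A$ light, and $A$ maximal. One exists, since $(Z,U)$ qualifies.

We claim that $Z\cup\{y\}$ is free for every $y\in U\setminus A$. Suppose that $(C,C')$ shows otherwise. Since $Z$ is free, $(A\cap C,A'\cup C')$ has order at least $|Z|$. By submodularity, $(A\cup C,A'\cap C')$ has order at most $|Z|$. Its first side is incident with at most $2b$ crossing edges, so it is light. This contradicts the maximality of $A$.

Thus, at each step, at most $b$ of the $M$ sets are excluded by each unit. We can greedily choose $t$ sets whose feet are distinct and form a free set $Z$ in every one of the $L$ units.

Any two halves $Z_1,Z_2$ of $Z$ are joined by $t/2$ node-disjoint paths in their unit. Otherwise Menger's theorem gives a separation $(A,A')$ of order less than $t/2$ with $Z_1\subseteq A$ and $Z_2\subseteq A'$. Say $A$ is light. Then $(A\cup Z_2,A')$ has order less than $t$, and its first side is light. This contradicts freeness.

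Play the game of Lemma 3.3 on the $t$ chosen sets with $m=1$, using one unit for each round. The resulting graph is a minor of $G$, and by Lemma 3.4 it has a $K_h$ minor. ∎

### 5.2 Cores

Write $f(A)$ for the weight of the flow paths contained in $A$. The *core* $U^\circ$ of a unit $U$ is a subset of $U$, possibly empty, that maximizes $f(U^\circ)-\delta(U^\circ)$. A *slot* of $U$ is an edge leaving $U^\circ$, oriented away from it. Let $n_U=\delta(U^\circ)$ and $N=\sum_U n_U$.

Comparing $U^\circ$ with $U$ gives $n_U\le\delta(U)$ and $f(U^\circ)\ge f(U)-\delta(U)$. Hence
$$N\le2\chi\le F,\qquad \sum_U f(U^\circ)\ge F-3\chi\ge4F/7 .$$

Let $x^\circ$ be the marginals of the paths contained in cores. For $A\subseteq U^\circ$, the paths in $U^\circ$ that meet $A$ have weight at most $x^\circ(A)+e(A,U^\circ\setminus A)$. Comparing $U^\circ$ with $U^\circ\setminus A$ therefore gives
$$e(A,V\setminus U^\circ)\le x^\circ(A)+2e(A,U^\circ\setminus A).\tag{3}$$

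**Lemma 5.4.** *Suppose that deleting at most $F/300$ edges leaves components that each meet at most $r\ge2$ cores. Then $\Omega(F/(\log r\cdot\operatorname{polylog}h))$ demands can be routed.*

*Proof.* In each component $C$, apply Lemma 3.1 to $x$, with ratio $100r$ and $\alpha=1/(600\lceil\log_2 100r\rceil)$. Altogether at most $F/150$ edges have been deleted. Call the resulting components *pieces*. If flow of value $F/10$ survives in well-linked pieces, apply Theorem 4.1.

Otherwise flow of value at least $4F/7-F/150-F/10>0.46F$ lies both inside cores and inside pieces $P\subseteq C$ with $x(P)\le x(C)/(100r)$. So the core nodes of such pieces have $x$-weight at least $0.9F$.

Within $C$, the core nodes whose unit has weight at most $x(C)/(100r)$ have total weight at most $x(C)/100$. Removing these leaves a set $Y$ with $x(Y)\ge F/2$, in which each node belongs to a unit heavier than its piece.

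For a piece $P$ meeting $Y$, let $U_i$ be the first unit meeting $P\cap Y$. The set $P\cap V(G_i)$ contains $P\cap Y$ and has smaller $x$-weight than $U_i$. It is therefore not closed at step $i$, which gives $\delta(P)>\rho\,x(P\cap Y)$. Summing over the pieces yields $F/75>F/60$, a contradiction. ∎

We now fix the remaining parameters. By Theorem 2.1(3), choose $\eta=1/O(\log h)$, at most 1, such that any set of pairs that cannot be separated by $F/300$ edges supports a flow of value $\eta F$. With $d$ from Theorem 2.1(1), put
$$\Lambda=\lceil2/\eta\rceil,\quad q=\frac1{8\Lambda},\quad L'=\frac{4L}{q},\quad q_1=\frac1{4(2L'+\Lambda)},\quad R=\Big\lceil\frac{32L'}{q_1^2\eta}\Big\rceil,\quad \beta=\frac{q^2\eta}{32},\quad\gamma=\frac{\beta}{4R^2},$$
$$D=\Big\lceil\frac{4d}{\beta}\Big\rceil,\quad s=2D+MD^L,\quad \tau=\frac{8sL}{\beta},\quad r=\Big\lceil\frac{16\tau L'}{\eta}\Big\rceil,\quad K=\frac{16s^2LR}{\beta}.$$
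The parameters in the first line, and their reciprocals, are at most $(L\log h)^{O(1)}$. Those in the second line have logarithm $O(L\log h+\log M)$, and only their logarithms will enter the loss.

By Lemma 5.4, we may assume that its hypothesis fails for this $r$.

### 5.3 Paths between cores

Order the units by increasing $n_U$, breaking ties arbitrarily. Write $U\prec U'$ for this order.

**Lemma 5.5.** *There is a flow $\phi$ of value at least $\eta F/2$, respecting the capacities, with the following properties.*

- *Each path joins the cores of two units $U\prec U'$, and meets these two cores only at its ends.*
- *Each path has at most $\Lambda$ crossing edges.*
- *The flow between any two units $U\prec U'$ is at most $2n_U/r$.*

*Proof.* We build the flow in $r$ phases. Say that $U'\succ U$ is *blocked* for $U$ if the flow accumulated between them exceeds $n_U/r$. Fewer than $r$ units are blocked for any $U$.

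Consider all node pairs in $U^\circ\times U'^\circ$ with $U\prec U'$ and $U'$ not blocked for $U$. If these pairs are separated, every component meets at most $r$ cores: those of its least unit and of units blocked for that unit. So more than $F/300$ edges are needed, and the pairs support a flow of value $\eta F$.

Shorten its paths so that each meets its two cores only at its ends, and add this flow with coefficient $1/r$. A phase adds at most $n_U/r$ at $U$, which gives the third property.

After $r$ phases the value is at least $\eta F$. Discard the paths with more than $\Lambda$ crossing edges. Their weight is at most $\chi/\Lambda\le\eta F/14$. ∎

We next extract integral paths. A *leg* of $U$ with *target* $U'\succ U$ is a path that:

- begins with a slot of $U$ and does not return to $U^\circ$;
- ends at its first node in $U'$;
- has at most $2\Lambda$ crossing edges.

We collect legs in rounds. The legs of one round are edge-disjoint. Each slot receives at most $L'$ legs, and these have distinct targets.

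A target is *common* for $U$ if at least $n_U/\tau$ slots of $U$ have a leg with that target. So at most $\tau L'$ targets are common for $U$. A slot is *finished* if it has $L'$ legs, or has a leg whose target is not common.

**Lemma 5.6.** *After at most $R$ rounds we can reach a state with at least $\eta F/8$ finished slots.*

*Proof.* Suppose that fewer slots are finished. Ignore the paths of $\phi$ with a finished slot at either end; their weight is less than $\eta F/8$. Also ignore those whose larger unit is common for the smaller; their weight is at most $2\tau L'N/r\le\eta F/8$.

Weight at least $\eta F/4$ remains. For a remaining path between $U\prec U'$, neither unit is a target of either end slot. Indeed, the targets of the slot at $U$ are all common, and those of the slot at $U'$ are larger than $U'$.

Independently make each unit a *source* with probability $q_1$, a *sink* with probability $q_1$, and neutral otherwise. A slot of a source or sink is *open* if it has fewer than $L'$ legs and all their targets are neutral. A remaining path is *usable* if $U$ is a source, $U'$ is a sink, both end slots are open, and all other units on the path are neutral.

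This requires at most $2L'+\Lambda$ units to be neutral, so it has probability at least $q_1^2/2$. Fix an outcome in which the usable flow has value $v\ge q_1^2\eta F/8$. We may assume $v\ge2$.

Delete the slots of sources and sinks that are not open. Identify all source cores to one node, and all sink cores to another. The usable flow is a single-commodity flow between these two nodes. Give cost 1 to crossing edges and cost 0 to the others. By integrality of minimum-cost flows, there are $\lfloor v\rfloor$ edge-disjoint paths of total cost at most $\Lambda\lfloor v\rfloor$. At least $v/4$ of them have cost at most $2\Lambda$.

Orient each such path from its smaller end unit, and stop it when it first enters the larger one. It is now a leg. Its slot is open, so the slot has room for it and its target is new for that slot.

Each round thus adds at least $q_1^2\eta F/32$ legs. There is room for only $L'N\le L'F$ legs, so there are at most $R$ rounds. ∎

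### 5.4 Finding hubs

Independently make each unit a *client* with probability $q$, a *host* with probability $q$, and neither otherwise. A leg *survives* if its own unit is a client, its target is a host, and it meets no other client or host. Given that its unit is a client, a leg survives with probability at least $q(1-4q\Lambda)=q/2$.

A *star* at a slot is one of the following:

- a *full star*: $L$ surviving legs from that slot;
- a *rare star*: one surviving leg from that slot whose target is not common.

A client's slot with $L'$ legs has at least $2L$ survivors in expectation. It therefore has a full star with probability at least $L/L'=q/4$. Any other finished slot of a client has a rare star with probability at least $q/2$.

Fix an outcome in which at least $q\cdot(q/4)\cdot\eta F/8=\beta F$ slots have a star, and choose one star at each. In particular, $N\ge\beta F$.

For each ordered pair of rounds $(i,j)$, apply Lemma 3.5 with the parameters $K,\gamma$. Let $\mathcal P$ and $\mathcal Q$ be the legs of stars from rounds $i$ and $j$, respectively. Divide $\mathcal P$ into classes according to the unit $U$ at which a leg starts, with the bounds $n_U$.

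**Lemma 5.7.** *Outcome (b) holds for some pair of rounds.*

*Proof.* Suppose that (a) always holds. At most $2\gamma NR^2\le\beta F/2$ legs are discarded. Remove the stars containing them. At least $\beta F/2$ stars remain. For every client $U$, each remaining star meets fewer than $LRn_U/K$ remaining stars of $U$.

Keep the clients with $n_U\ge1$ that have at least $\beta n_U/4$ remaining stars. Their values $n_U$ sum to at least $\beta F/4$.

The *body* of a star is the union of its legs without their last nodes. It is connected, meets its own client, and avoids all hosts and all other clients.

We grow disjoint connected *regions*, one for each kept client, starting from the client itself. We also record *neighbors* of each client. Process the kept clients in decreasing order. For a client $U$, make $s$ steps. In each step choose a remaining star of $U$ such that:

1. it meets no star previously chosen for $U$;
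2. it meets no star chosen for a client already recorded as a neighbor of $U$;
3. if it is rare, its target differs from all targets of stars previously chosen for $U$.

Each step records at most one client, so conditions 1 and 2 involve at most $2s^2$ stars. They exclude fewer than $2s^2LRn_U/K=\beta n_U/8$ choices. Condition 3 excludes at most $sLn_U/\tau=\beta n_U/8$ choices. So a choice exists.

If the chosen body avoids all other regions, add it to the region of $U$, record its targets as neighbors of $U$, and call the star *complete*.

Otherwise follow one of its legs until just before it first enters another region. Add this initial part to the region of $U$, and record the owner of the other region as a neighbor. The node entered lies on a star chosen for an earlier client. By condition 2, that client is a new neighbor.

Contracting the regions and hosts gives a minor of $G$ in which all recorded pairs are adjacent. Let $D_U$ be the number of neighbors recorded for $U$. Every one of them is larger than $U$. For each integer $\theta\ge1$, Theorem 2.1(1) therefore gives
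$$\sum_{U:\,n_U\ge\theta}D_U\le d\cdot\#\{U:n_U\ge\theta\}.$$
Summing over $\theta$ yields $\sum_U n_UD_U\le dN\le dF$. Hence some kept client has $D_U\le4d/\beta\le D$.

For this client, at most $D$ chosen stars are incomplete. By condition 3, at most $D$ are complete and rare. So at least $s-2D=MD^L$ are complete and full, and their targets come from a set of at most $D$ hosts. Some $M$ of them have the same $L$ targets. Their bodies are disjoint by condition 1, contradicting Lemma 5.3. ∎

### 5.5 Routing through the hubs

Fix families $\mathcal P,\mathcal Q$ for which (b) holds. Let $k_U$ be the number of legs of client $U$ that lie in hubs. Then
$$\sum_U k_U\ge\gamma N/8\ge\gamma\beta F/8 .$$

Form a graph $G_U$ from $G[U^\circ]$ by adding one new node for each hub of $U$. For each leg in that hub, join the new node by an edge to the first node of the leg. At most $8K$ nodes are added, so $G_U$ has no $K_{\lceil h+8K\rceil}$ minor.

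The $k_U$ legs use distinct slots. By (3) and max-flow min-cut, we can send one unit through each new edge into $U^\circ$, with load at most 2 on the edges of $G[U^\circ]$, so that each node $v$ absorbs an amount $y(v)\le x^\circ(v)$.

For each $v$, take a $y(v)/x^\circ(v)$ share of every path of $f$ in $U^\circ$ that ends at $v$. Extend this share by a walk from $v$ to a new node and back, following the flow just constructed. The resulting walks have total weight $k_U$. Each demand has weight at most 2, and each edge has load at most 4.

Dividing by 4 gives a fractional solution in $G_U$ whose walks all meet the new nodes. By Corollary 4.3, we can route $\Omega(k_U/\operatorname{polylog}(hK))$ demands in $G_U$. Keep at most $k_U$ of them.

Cut these paths at the new nodes into *segments* in $G[U^\circ]$, allowing single nodes. Consider the family consisting of all segments, over all clients, together with $\mathcal P\cup\mathcal Q$. It has $O(N)=O(F)$ members.

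This family covers each edge at most twice. The segments use only edges inside client cores, with congestion 2. Surviving legs use no such edge, and those in $\mathcal P\cup\mathcal Q$ come from at most two rounds.

Each passage of a routed path through a new node corresponds to two legs in a common hub, and each leg occurs in at most two passages. Replace the passages by the chains of Lemma 3.5(b), with $\mu=2$. Every routed path becomes a probability distribution on chains joining its demand, and all loads are $O(\gamma^{-1}\log(K/\gamma))$.

The total weight of these chains is $\Omega(\gamma\beta F/\operatorname{polylog}(hK))$. Lemma 3.2 now routes $F/(L\log h+\log M)^{O(1)}$ demands in $G$. This proves Theorem 5.1. ∎

## 6 MEDP in Bounded Genus Graphs

*Proof of Theorem 1.2.* Embed $G$, drawing parallel edges side by side, and move the ends of the demands to new leaves. Replace each node of degree $r>4$ by an $r\times r$ grid. Attach its edges along the first row in their cyclic order. The new graph embeds in the same surface and has maximum degree 4.

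Flow entering a grid at column $i$ and leaving at column $j$ can descend column $i$, cross along a uniformly random row, and ascend column $j$. This puts load at most 1 on every grid edge, so the LP value does not decrease. Conversely, contracting the grids turns a routing in the new graph into a routing in $G$ with no larger congestion.

By Euler's formula, the new graph excludes $K_h$ for some $h=O(\sqrt{g+1})$. Apply Theorem 1.1. ∎

The same replacement shows that the bounds are optimal up to the exponent. Apply it to the $n$-node instances of [2], whose gap is $(\log n)^{\Omega(1/c)}$ for fixed congestion $c$. The gap does not decrease, the maximum degree becomes 4, and both the genus and the order of the largest clique minor are $n^{O(1)}$. Thus gaps of $(\log h)^{\Omega(1/c)}$ and $(\log g)^{\Omega(1/c)}$ occur.

## 7 Open Problems and Concluding Remarks

The main remaining question is whether the gap is $\operatorname{polylog}h$ for arbitrary degrees and capacities. Theorem 4.1 already has this form. The obstacle is Lemma 5.3: a unit containing a node of very high degree need not support node-disjoint matchings. Many disjoint connected sets can then be adjacent to the same $h-2$ units, and our argument spends a number of rounds polynomial in $h$ to get past them.

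It would also be useful to make the proof algorithmic. The choice of minimum closed sets, the cut strategy of Lemma 3.3, and Theorem 2.2 are all used non-constructively.

Finally, the proof discards demands freely, so it says nothing about demands with different profits. We have made no attempt to optimize the exponents.

## References

[1] N. Alon, P. Seymour, R. Thomas. A separator theorem for nonplanar graphs. *J. Amer. Math. Soc.* 3, 1990.

[2] M. Andrews, J. Chuzhoy, V. Guruswami, S. Khanna, K. Talwar, L. Zhang. Inapproximability of edge-disjoint paths and low congestion routing on undirected graphs. *Combinatorica* 30, 2010.

[3] I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin. Disorder, entropy and harmonic functions. *Ann. Probab.* 43, 2015.

[4] C. Chekuri, J. Chuzhoy. Degree-3 treewidth sparsifiers. *SODA*, 2015.

[5] C. Chekuri, J. Chuzhoy. Polynomial bounds for the grid-minor theorem. *J. ACM* 63, 2016.

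[6] C. Chekuri, S. Khanna, F. B. Shepherd. Multicommodity flow, well-linked terminals, and routing problems. *STOC*, 2005.

[7] C. Chekuri, S. Khanna, F. B. Shepherd. Edge-disjoint paths in planar graphs with constant congestion. *SIAM J. Comput.* 39, 2009.

[8] C. Chekuri, G. Naves, F. B. Shepherd. Maximum edge-disjoint paths in $k$-sums of graphs. *ICALP*, 2013. arXiv:1303.4897.

[9] J. Chuzhoy. Routing in undirected graphs with constant congestion. *SIAM J. Comput.* 45, 2016.

[10] J. Chuzhoy. Excluded grid theorem: improved and simplified. *STOC*, 2015. Full version: Improved bounds for the excluded grid theorem, arXiv:1602.02629.

[11] J. Chuzhoy, S. Li. A polylogarithmic approximation algorithm for edge-disjoint paths with congestion 2. *J. ACM* 63, 2016.

[12] M. Conforti, R. Hassin, R. Ravi. Reconstructing edge-disjoint flow paths. *Oper. Res. Lett.* 31, 2003.

[13] J. Conroy, A. Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. *STOC*, 2025. arXiv:2504.00278. The multicut bound follows there from the reduction in [20].

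[14] A. Ene, M. Mnich, M. Pilipczuk, A. Risteski. On routing disjoint paths in bounded treewidth graphs. *SWAT*, 2016.

[15] N. Garg, V. Vazirani, M. Yannakakis. Primal-dual approximation algorithms for integral flow and multicut in trees. *Algorithmica* 18, 1997.

[16] K. Kawarabayashi, Y. Kobayashi. Linear min-max relation between the treewidth of an $H$-minor-free graph and its largest grid minor. *J. Combin. Theory Ser. B* 141, 2020.

[17] R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.

[18] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM* 56, 2009.

[19] A. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. *Combinatorica* 4, 1984.

[20] É. Tardos, V. Vazirani. Improved bounds for the max-flow min-multicut ratio for planar and $K_{r,r}$-free graphs. *Inform. Process. Lett.* 47, 1993.

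[21] B. Reed, D. Wood. Polynomial treewidth forces a large grid-like-minor. *European J. Combin.* 33, 2012.

[22] N. Robertson, P. Seymour. Graph minors X. Obstructions to tree-decomposition. *J. Combin. Theory Ser. B* 52, 1991.

[23] L. Séguin-Charbonneau, F. B. Shepherd. Maximum edge-disjoint paths in planar graphs with congestion 2. *Math. Program.* 188, 2021.

[24] A. Thomason. An extremal function for contractions of graphs. *Math. Proc. Cambridge Philos. Soc.* 95, 1984.
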